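\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{question*}{Question}

\def\ord{\operatorname{ord}}
\def\idx{\operatorname{ind}}
\def\gal{\operatorname{Gal}}
\def\alg{{\operatorname{alg}}}
\def\D{\mathcal D}
\def\N{\mathcal N}
\def\O{\mathcal O}
\def\SS{\mathcal S}
\def\FF{\mathbb F}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\GG{\mathbb G}
\renewcommand{\AA}{\mathbb A}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\puis}[1]{#1\{\!\{t\}\!\}}

\title[A differential transcendence result]{A differential transcendence result for algebraic difference equations}
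\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that if a system of rational difference equations has a differentially algebraic generic solution, then the system confines its singularities: on a suitable birational model it is, in codimension one, a covering map of orbifolds.
There is no restriction on the order or the degree.
H\"older's theorem on the Gamma function and Ritt's theorem on the equations satisfied by Poincar\'e functions are special cases.
A version for several solutions is also obtained.
These results are deduced from a finiteness theorem in differential algebra: an algebraic differential equation has only finitely many families of singular Puiseux series solutions with the full number of parameters.
In particular, a foliation by curves, in any dimension, has only finitely many dicritical divisors.
\end{abstract}

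\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
Kamensky and Moosa~\cite{km} proved that if every three solutions of an autonomous rational difference equation are as independent as they can be, then so is any number of solutions.
Their model was a theorem on differential equations~\cite{fjm}, in which derivatives play the part of transforms; see also~\cite{freitag}.
The solutions met in analysis have both transforms and derivatives, and the oldest transcendence theorems for difference equations concern the derivatives.
H\"older~\cite{holder} showed that the Gamma function satisfies no algebraic differential equation.
Ritt~\cite{ritt} showed the same for the nonconstant meromorphic solutions of $y(qz)=f(y(z))$, where $f$ is rational of degree at least two, unless $f$ is conjugate to a power, Chebyshev or Latt\`es map.

Here is a setting that covers both.
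Fix an algebraically closed field~$\FF$ of characteristic zero with an endomorphism~$\sigma$ and a derivation~$\delta$.
Fix also an algebraically closed differential subfield~$k$ such that
\begin{itemize}
\item $\sigma(k)=k$, and $\delta\sigma=\lambda\sigma\delta$ for some $\lambda\in k^\times$;
\item $k$ contains the field $\ker\delta$ of constants of~$\FF$, and is algebraic over a differentially finitely generated extension of it.
\end{itemize}
For instance, $\FF$ can be the algebraic closure of the field of meromorphic functions on~$\CC$, with $\sigma$ induced by $z\mapsto z+1$ or $z\mapsto qz$, or the field of Puiseux series, with $\sigma$ induced by $z\mapsto z^p$.
In these cases $k$ can be $\CC$ or $\CC(z)^{\alg}$.

A \emph{rational $\sigma$-variety} is an irreducible variety $V$ over $k$ with a dominant rational map $\phi:V\dto V^\sigma$.
We take $V$ to be normal.
A \emph{generic solution} is a point $a\in V(\FF)$, Zariski generic over~$k$, with $\sigma(a)=\phi(a)$.
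An arbitrary solution is a generic solution of the restriction of $\phi$ to its locus, so little is lost by considering these.
The scalar equation
\begin{equation}\label{E}
\sigma^n(y)=f\big(y,\sigma(y),\dots,\sigma^{n-1}(y)\big)\tag{E}
\end{equation}
is the case where $V=\AA^n$ and $\phi=(y_1,\dots,y_{n-1},f(y_0,\dots,y_{n-1}))$.

\begin{question*}
Which rational $\sigma$-varieties can have a generic solution that is differentially algebraic over~$k$?
\end{question*}

For linear equations over $\CC(z)$ this is well understood, through the work of Hardouin and Singer~\cite{hs}, Sch\"afke and Singer~\cite{ss}, and Adamczewski, Dreyfus and Hardouin~\cite{adh}.
For autonomous equations of order one, Ritt's theorem was extended by Becker and Bergweiler~\cite{bb} and by Casale~\cite{casale}.
For nonlinear equations of higher order we know of no general criterion.
(Mixed systems are studied from the side of model theory in~\cite{ls}.)

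We give a criterion in terms of singularities.
A \emph{prime divisor} of $k(V)$ is an irreducible hypersurface on some normal birational model of~$V$, identified with its valuation.
The map $\phi$ extends $\sigma$ to $k(V)$.
It thereby assigns to each prime divisor~$D$ an image $TD$ and a ramification index $e(D)$, determined by
$$\ord_D(\sigma h)=e(D)\ord_{TD}(h)\qquad\text{for all }h\in k(V)^\times.$$

\begin{definition*}
$(V,\phi)$ is \emph{confined} if there are a set $\D$ of prime divisors of $k(V)$ and a function $\nu:\D\to\{1,2,3,\dots\}$ such that
\begin{itemize}
\item[(a)] $\D$ differs from the set of prime divisors on $V$ by a finite set, and $T^{-1}(\D)=\D$;
\item[(b)] $\nu(D)=1$ for all but finitely many $D$, and $\nu(TD)=e(D)\nu(D)$ for all $D\in\D$.
\end{itemize}
\end{definition*}

This is a birational invariant.
When $\phi$ is birational it says that, on a suitable quasi-projective model, neither $\phi$ nor $\phi^{-1}$ contracts a hypersurface.
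That is an algebraic form of the singularity confinement of Grammaticos, Ramani and Papageorgiou~\cite{grp}.
It is studied as pseudo-regularisability in~\cite{cc,lu}, from where we take the idea of working with sets of hypersurfaces up to finite differences.
When $\dim V=1$ and $\deg\phi>1$ it says that $\phi$ is a covering map of a parabolic orbifold.

\begin{maintheorem}\label{thm1}
If a rational $\sigma$-variety has a generic solution that is differentially algebraic over~$k$, then it is confined.
\end{maintheorem}

This appears as Theorem~\ref{confine} below.
To apply it one usually has only to follow one hypersurface, which either is contracted and never recovered, or is critical and has an infinite orbit (Lemma~\ref{test}).
For example, every nonconstant meromorphic solution of
$$y(z+2)=y(z)\,y(z+1)+1$$
is differentially transcendental.
Theorem~\ref{general} is a version for arbitrary algebraic difference equations, not necessarily solved for the highest transform.

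Noninvertible confined systems are very special.
Following~\cite{km}, call $(V,\phi)$ \emph{strongly primitive} if no finite extension of $k(V)$, with any extension of $\sigma$ to it, has a $\sigma$-stable subfield whose transcendence degree over $k$ is strictly between $0$ and $\dim V$.

\begin{maintheorem}\label{thm2}
Suppose \eqref{E} has a generic solution that is differentially algebraic over~$k$.
\begin{itemize}
\item[(a)] If $n=1$ and $\deg f\geq2$, then $f$ is a finite quotient of a translate of an isogeny of $\GG_m$ or of elliptic curves.
\item[(b)] Suppose $f$ is a polynomial that is monic of degree at least two in $y_0$, and the associated $\sigma$-variety is strongly primitive.
Then there is a transcendence basis $u_1,\dots,u_n$ of $k(y_0,\dots,y_{n-1})^{\alg}$ over~$k$ such that $\sigma(u_i)=c_i\prod_ju_j^{m_{ij}}$, with $c_i\in k^\times$ and $m_{ij}\in\ZZ$.
\end{itemize}
\end{maintheorem}

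Part~(a) gives Ritt's list of equations, now with variable coefficients.
Part~(b) is an analogue in every order.
Returning to the theme of~\cite{km}, we also treat several solutions at once.

\begin{maintheorem}\label{thm3}
Suppose $(V,\phi)$ is not confined and its generic type is orthogonal to the fixed field.
If $a_1,\dots,a_m$ are generic solutions that are algebraically independent over $k$, then none of them is differentially algebraic over the differential field generated by $k$ and the others.
\end{maintheorem}

In order one this says that the solutions and all their derivatives are algebraically independent.

Confinement is necessary for differential algebraicity, but we do not claim that it is sufficient.
In particular, our results say nothing about confined invertible systems such as H\'enon maps and the discrete Painlev\'e equations.

\subsection{The underlying finiteness theorem}
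Let $L$ be a differential field extension of $k$ that is finitely generated as a field.
It is the function field of a system of ordinary differential equations.
Call a prime divisor of $L$ \emph{transversal} if it comes from a family of Puiseux series solutions, around a movable point, that has as many parameters as the general solution (Definition~\ref{def:trans}).
The families of Laurent series of this kind are the principal balances of Painlev\'e analysis~\cite{avm}.
They supply the divisors that one adds to the phase space to get Okamoto's spaces of initial conditions~\cite{okamoto}.

\begin{maintheorem}\label{thm4}
Each $x\in L^\times$ has only finitely many transversal zeros and poles.
\end{maintheorem}

This appears as Theorem~\ref{finite}, and holds over any algebraically closed differential field of characteristic zero.
It implies that the transversal divisors of $L$ agree, up to a finite set, with the non-invariant divisors on any one model.
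The point is that they are intrinsic to $(L,\delta)$, so that $\sigma$ must preserve them.

Theorem~\ref{thm4} also implies that a foliation by curves has only finitely many dicritical divisors (Corollary~\ref{dicritical}).
In dimensions two and three one can approach this through reduction of singularities of vector fields~\cite{seidenberg,mp}.
We are not aware of such a reduction, or of the finiteness statement, in higher dimension.
Our proof resolves only divisors of functions, never the vector field.

\subsection{Plan of the paper}
Section~\ref{sec:prelim} collects preliminaries.
Transversal divisors are introduced in Section~\ref{sec:trans}, and Theorem~\ref{thm4} is proved in Section~\ref{sec:bound}.
Theorem~\ref{thm1} is deduced in Section~\ref{sec:confine}, Theorem~\ref{thm3} in Section~\ref{sec:several}, and Theorem~\ref{thm2} in Section~\ref{sec:noninv}.
Section~\ref{sec:examples} works out two examples.

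\section{Preliminaries}\label{sec:prelim}

\subsection{Prime divisors}
Let $L/k$ be a finitely generated field extension of transcendence degree~$n$.
Its prime divisors are the discrete valuations of $L$, trivial on $k$, whose residue field has transcendence degree $n-1$.
We write $\O_E$ for the valuation ring of $E$.
We use the following standard facts.
The restriction of a prime divisor to an intermediate field is trivial or a prime divisor.
In a finite extension, each prime divisor has a finite, nonzero number of prime divisors above it.
The sets of prime divisors on two normal models differ by a finite set.
If two fields are linearly disjoint over a third, then valuations on them that agree on the third have a common extension to the compositum.

In particular, the map $T$ of the Introduction is surjective and finite-to-one.
So a finite set $\Sigma$ with $T^{-1}(\Sigma)\subseteq\Sigma$ satisfies $T^{-1}(\Sigma)=\Sigma$.

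\subsection{A test for confinement}

\begin{lemma}\label{test}
Suppose $(V,\phi)$ is confined.
Let $D$ be a prime divisor whose forward orbit under $T$ is infinite, and infinitely many of whose iterated preimages lie on~$V$.
Then $e(D)=1$, and $T^jD$ lies on $V$ for all large $j$.
\end{lemma}

\begin{proof}
Some iterated preimage of $D$ is in $\D$, so every $T^jD$ is.
These are distinct.
So, for large $j$, $T^jD$ lies on $V$ and $\nu(T^jD)=1$.
Finally, $e(D)$ divides $\nu(T^jD)$ when $j\geq1$.
\end{proof}

\subsection{Invariant hypersurfaces}
The following extension of Jouanolou's theorem~\cite{jouanolou} is due to Hrushovski and, for nonconstant coefficients, to Freitag and Moosa~\cite{fm}.

\begin{fact}\label{jouanolou}
Let $k$ be as in the Introduction, and let $U$ be an irreducible affine variety over $k$, with a derivation of $k[U]$ extending $\delta$.
If all the constants of $k(U)$ lie in $k$, then only finitely many irreducible hypersurfaces of $U$ are \emph{invariant}, that is, have a $\delta$-stable ideal.
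\end{fact}

\section{Transversality}\label{sec:trans}

\noindent
In this section and the next, $(k,\delta)$ is any algebraically closed differential field of characteristic zero.
We fix a differential field extension $L$, finitely generated as a field, of transcendence degree $n\geq1$.

For a field $\kappa$ we write $\puis\kappa=\bigcup_N\kappa((t^{1/N}))$.
This field carries the derivation $d/dt$ and the valuation $v$ with $v(t)=1$.
The \emph{exponents} of a series are those whose coefficient is nonzero.

\begin{definition}\label{def:trans}
Let $E$ be a prime divisor of $L$, and let $\kappa_E$ be an algebraic closure of its residue field.
We say that $E$ is \emph{transversal} if there is an embedding of differential fields $L\to\puis{\kappa_E}$ under which $\O_E$ is defined by $v\geq0$ and the residue map is the constant term.
\end{definition}

We fix such an embedding for each transversal $E$, and write $v_E$ for the induced valuation.
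If $v_E(y)\neq0$ then $v_E(y/\delta y)=1$.
So the normalisation of $v_E$ is intrinsic, and $v_E(L^\times)=\frac1e\ZZ$ for a positive integer $e$.
We call $e$ the \emph{index} of $E$, written $\idx(E)$.

If all derivatives of $y$ lie in $\O_E$, then the expansion of $y$ is its Taylor series $\sum_i\overline{\delta^iy}\,t^i/i!$, where the bar denotes the residue.
In particular, the expansions of elements of $k$ lie in $k[[t]]$ and do not depend on $E$.

\begin{lemma}\label{flowbox}
Let $s$ be a uniformiser at $E$, and let $e\geq1$.
If $s^{e-1}\delta$ maps $\O_E$ into itself and sends $s$ to a unit, then $E$ is transversal of index $e$.
\end{lemma}

\begin{proof}
The derivation $\delta_1=\delta/\delta(s)$ preserves $\O_E$, and $\delta_1s=1$.
So $y\mapsto\sum_i\overline{\delta_1^iy}\,S^i/i!$ embeds $\O_E$ in $\kappa_E[[S]]$, taking $s$ to $S$ and $\delta_1$ to $d/dS$.
It takes $\delta$ to $S^{1-e}w\,d/dS$ for a unit $w$.
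Put $t=\int S^{e-1}w^{-1}dS$.
Then $\kappa_E((S))=\kappa_E((t^{1/e}))$ and $\delta=d/dt$.
\end{proof}

\begin{lemma}\label{functorial}
\begin{itemize}
\item[(a)] Let $L'/L$ be finite, and let $E'$ lie above $E$ with ramification index $r$.
Then $E'$ is transversal if and only if $E$ is, and in that case $\idx(E')=r\idx(E)$.
\item[(b)] Multiplying $\delta$ by $\lambda\in k^\times$ affects neither transversality nor the index.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The field $\puis{\kappa_E}$ is algebraically closed, so every extension of $v_E$ to $L'$ is induced by an extension of the embedding.
That extension is differential, because derivations extend uniquely to algebraic extensions.
The converse follows by restriction, and the formula by comparing value groups.
For (b), replace $t$ by $\int\lambda^{-1}dt$.
\end{proof}

Next we differentiate a family of solutions with respect to its parameters.
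Given a transversal $E$, let $\partial_0$ be a derivation of $\kappa_E$ that extends $\delta|_k$, and let $\partial_1,\dots,\partial_{n-1}$ be a basis of the $k$-derivations of $\kappa_E$.
Let these act on $\puis{\kappa_E}$ coefficientwise, and set
$$D_0=\frac{d}{dt}-\partial_0,\qquad D_i=\partial_i\quad(1\leq i<n).$$

\begin{lemma}\label{basis}
The $D_i$ commute with $d/dt$.
Their restrictions to $L$ form a basis of the space of $k$-derivations $L\to\puis{\kappa_E}$.
\end{lemma}

\begin{proof}
The first statement is clear, and the $D_i$ kill the Taylor series of elements of $k$.
Take a uniformiser $s$, and $c_1,\dots,c_{n-1}\in\O_E$ with algebraically independent residues.
Then $v(D_0s)=v(s)-1$ and $v(D_0c_j)>-1$.
For $i\geq1$ we have $v(D_is)\geq v(s)$, and the matrix $(D_ic_j)_{i,j\geq1}$ is integral with invertible reduction.
So the determinant of the $D_i$ applied to $s,c_1,\dots,c_{n-1}$ has valuation $v(s)-1$, and is nonzero.
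\end{proof}

\section{Bounding transversality}\label{sec:bound}

\noindent
The goal of this section is the following.

\begin{theorem}\label{finite}
For each $x\in L^\times$, only finitely many transversal prime divisors $E$ have $v_E(x)\neq0$.
\end{theorem}

It suffices to show that the set $\SS$ of transversal $E$ with $v_E(x)>0$ is finite.
We may assume it is nonempty, so that $x\notin k$ and $\delta x\neq0$.
Put
$$\theta=\frac{x}{\delta x}\,\delta.$$
For each $E\in\SS$ this extends to the derivation $\frac{x}{\delta x}\frac{d}{dt}$ of $\puis{\kappa_E}$.
For every nonzero series $h$,
\begin{equation}\label{euler}
v(\theta h/h)\geq0,\quad\text{and the constant term of $\theta h/h$ is $v(h)/v(x)$.}
\end{equation}

We first bound the leading exponents of the families in $\SS$, and the exponents at which their parameters enter.
Then we bound the denominators of the exponents in between.

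\subsection{Bounding exponents}
The first half of the next proof is a logarithmic form of Teissier's idealistic Bertini theorem~\cite{teissier}.

\begin{proposition}\label{residues}
For each $r\in L$, only finitely many rational numbers occur as the residue of $r$ at a member of $\SS$.
\end{proposition}

\begin{proof}
We may assume $r\notin k$.
Choose a smooth projective model $Y$ of $L$ on which $r$ is a morphism to $\PP^1$.
Arrange also that the divisors of $x$, and of the nonzero functions among $\theta r,\dots,\theta^nr$, are supported in a simple normal crossings divisor $B$.
By generic smoothness, applied to $Y$ and to the intersections of components of $B$, all but finitely many $c\in k$ have the following property.
At each point of $r^{-1}(c)$, the function $r-c$ and local equations of the components of $B$ through that point are part of a system of local co-ordinates.
Suppose, toward a contradiction, that a rational number $c$ with this property is the residue of $r$ at some $E\in\SS$.

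\smallskip\noindent
\emph{Claim 1. There is a $k$-derivation $\partial$ of $L$ with $\partial x=0$, $\partial r=1$, and $v_E(\partial\theta^jr)>0$ for $1\leq j\leq n$.}

Take a closed point in the centre of $E$ on $Y$.
Its local ring is contained in $\O_E$.
Let $r-c,z_2,\dots,z_n$ be local co-ordinates there, as above.
Each of $x$ and the nonzero $\theta^jr$ is a unit times a Laurent monomial in the $z_i$.
As $v_E(x)>0$, some $z_i$ occurs in $x$ with a nonzero exponent.
Write $\xi=z_i\,\partial/\partial z_i$.
Then $\xi x/x$ is a unit, and we set
$$\partial=\frac{\partial}{\partial r}-\frac{\partial x/\partial r}{\xi x}\,\xi.$$
We have $\partial x=0$ and $\partial r=1$, and $\partial h/h$ is regular at our point whenever $h$ is a unit times a monomial in the $z_i$.
Hence $v_E(\partial\theta^jr)\geq v_E(\theta^jr)$.
The latter is positive by~\eqref{euler}, since $\theta^jr=\theta^j(r-c)$.
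This proves the claim.

\smallskip\noindent
\emph{Claim 2. There are $s\leq n$ and $g_0,\dots,g_s\in\puis{\kappa_E}$, with $v(g_0)=0$ and all $v(g_j)\geq0$, such that $\sum_jg_j\,\partial\theta^jr=0$ for every $k$-derivation $\partial$ of $L$ that kills $x$.}

For $0\leq i<n$ let $\Delta_i=\partial_i-(\partial_ix/x)\theta$.
These derivations kill $x$ and do not decrease valuations.
They commute with $\theta$, because $[\Delta_i,\theta]$ is a multiple of $d/dt$ that kills $x$.
Moreover $\Delta_i=\pm\big(D_i-(D_ix/x)\theta\big)$.
So, by Lemma~\ref{basis}, every $k$-derivation of $L$ that kills $x$ is a linear combination of the $\Delta_i$ over $\puis{\kappa_E}$.

The series $\Delta_ir=\Delta_i(r-c)$ have positive valuation.
Choose a basis $h_1,\dots,h_s$ of their $\kappa_E$-span with distinct valuations, and put $o_l=v(h_l)/v(x)>0$.
By~\eqref{euler}, the matrix $(\theta^jh_l/h_l)$, for $0\leq j<s$ and $1\leq l\leq s$, is integral, and its reduction is the Vandermonde matrix $(o_l^j)$.
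So there is an operator $\sum_{j\leq s}g_j\theta^j$ with integral coefficients and $g_s=1$ that kills every $h_l$.
Its reduction is $\prod_l(\theta-o_l)$, so $g_0$ is a unit.
Now $\sum_jg_j\Delta_i\theta^jr=\sum_jg_j\theta^j\Delta_ir=0$ for every $i$, which proves the claim.

\smallskip
Applying Claim~2 to the derivation of Claim~1 gives $v(g_0)>0$, a contradiction.
\end{proof}

For a transcendence basis $y_1,\dots,y_n$ of $L/k$, let $J_E=\det(D_iy_j)$.
It is nonzero by Lemma~\ref{basis}, and its valuation does not depend on the choice of the $\partial_i$.

\begin{corollary}\label{values}
As $E$ ranges over $\SS$, each of $v_E(y)$, for a fixed $y\in L^\times$, and $v(J_E)$, for a fixed transcendence basis, takes only finitely many values.
\end{corollary}

\begin{proof}
The residue of $\delta(x/\delta x)$ is $1/v_E(x)$, and that of $\theta y/y$ is $v_E(y)/v_E(x)$.
So Proposition~\ref{residues} applies to $v_E(y)$.
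Next write $d(\delta y_j)=\sum_lA_{jl}\,dy_l$ in $\Omega_{L/k}$.
As the $D_i$ commute with $d/dt$, we get $dJ_E/dt=\operatorname{tr}(A)J_E$.
So, by~\eqref{euler}, $v(J_E)/v_E(x)$ is the residue of the fixed element $\operatorname{tr}(A)\,x/\delta x$ of $L$.
\end{proof}

\subsection{Bounding denominators}
The variable $t$ need not lie in $L$, but it can be approximated there, uniformly in $E$.
Write $\vartheta=t\,d/dt$.

\begin{lemma}\label{clock}
Let $y\in L$, let $N\geq1$ and $R>0$, and let $a\in\frac1N\ZZ$ be positive.
There is $g\in L$ with the following property.
Suppose $E$ is transversal and $v_E(y)=a$.
Let $a+\rho$ be the least exponent of $y$ outside $\frac1N\ZZ$, with $\rho=\infty$ if there is none.
Then $v(g/t-1)=\rho$ if $\rho\leq R$, and $v(g/t-1)>R$ otherwise.
\end{lemma}

\begin{proof}
We may assume that some such $E$ exists.
Define
$$g_0=\frac{ay}{\delta y},\qquad g_l=\frac{\eta g_{l-1}+g_{l-1}/\delta g_{l-1}}{1+\eta}\quad\text{where }\eta=\frac lN.$$
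Write $y=bt^a(1+\epsilon)$ with $b\in\kappa_E$ and $v(\epsilon)>0$, and write $g_l=t(1+\epsilon_l)$.
Then
$$\epsilon_0=-\frac{\vartheta\epsilon}{a}+\cdots,\qquad\epsilon_l=\frac{\eta\epsilon_{l-1}-\vartheta\epsilon_{l-1}}{1+\eta}+\cdots.$$
The dots stand for power series without constant or linear terms, in $(\epsilon,\vartheta\epsilon)$ and $(\epsilon_{l-1},\vartheta\epsilon_{l-1})$ respectively.
The linear part multiplies the coefficient of $t^\rho$ by $-\rho/a$ or by $(\eta-\rho)/(1+\eta)$, neither of which is zero.
So $\rho$ is the least exponent of each $\epsilon_l$ outside $\frac1N\ZZ$.
The $l$th linear part also kills $t^{l/N}$.
By induction, $v(\epsilon_l)\geq\min\{(l+1)/N,\rho\}$.
Take $g=g_l$ with $l\geq RN$.
\end{proof}

Suppose from now on, toward a contradiction, that $\SS$ is infinite.
Fix a nonprincipal ultrafilter on $\SS$, to which the phrase ``almost all'' will refer.
The second half of the next proof adapts the Newton polygon argument of Grigoriev and Singer~\cite{gs}.

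\begin{lemma}\label{denominators}
Let $y\in L^\times$ have $v_E(y)>0$ for all $E\in\SS$, and let $R>0$.
There is $N$ such that, for almost all $E$, the exponents of $y$ that are at most $R$ lie in $\frac1N\ZZ$.
\end{lemma}

\begin{proof}
Suppose not.
By Corollary~\ref{values}, $v_E(y)$ has the same value $a$ for almost all $E$.
Let $N$ be such that $Na\in\ZZ$.
For almost all $E$, the least exponent $a+\rho$ of $y$ outside $\frac1N\ZZ$ is at most $R$.
With $g$ as in Lemma~\ref{clock}, we have $\rho=v_E(\delta g-1)$.
So $\rho$ too is the same for almost all $E$, by Corollary~\ref{values}.
The exponents below $a+\rho$ lie in a fixed finite set, so they are also the same for almost all $E$.
Enlarge $N$ and repeat.
We obtain rational numbers $0<a_1<a_2<\dots\leq R$ such that, for each $j$, the first $j$ exponents of $y$ are $a_1,\dots,a_j$ for almost all $E$.

Let $\kappa$ be the ultraproduct of the $\kappa_E$, and let $b_j\in\kappa^\times$ be the class of the coefficients of $t^{a_j}$ in $y$.
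Put
$$p_j=\sum_{i\leq j}b_it^{a_i},\qquad P_j=(p_j,\vartheta p_j,\dots,\vartheta^np_j).$$
For $G\in k((t))[Y_0,\dots,Y_n]$, write $G(Y+W)=\sum_\alpha G_\alpha(Y)W^\alpha$.
Say that $G$ is \emph{stable at $j$} if
$$v(G(P_j))<v(G_\alpha(P_j))+|\alpha|a_{j+1}\quad\text{for all }\alpha\neq0.$$
In that case Taylor's formula shows that $G$ is stable at every $j'\geq j$, and that $G(P_{j'})$ has the same leading term as $G(P_j)$.

The elements $y,\delta y,\dots,\delta^ny$ are algebraically dependent over $k$, and the expansions of elements of $k$ do not depend on $E$.
So there is a nonzero $F\in k((t))[Y_0,\dots,Y_n]$ with $F(y,\vartheta y,\dots,\vartheta^ny)=0$ for every $E$.
This $F$ is never stable.
Indeed, stability at $j$ is implied by finitely many polynomial equations and inequations over $k$ that hold of $b_1,\dots,b_j$.
These would hold of the coefficients of $y$ for almost all $E$, and Taylor's formula would give $F(y,\vartheta y,\dots,\vartheta^ny)\neq0$.

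Let $G$ be a nonzero polynomial of least degree that is never stable.
It is not constant.
For large $j$, each partial derivative $G_i=\partial G/\partial Y_i$ is zero or stable at $j$.
So $\mu=\min_iv(G_i(P_j))$, and the coefficient $\gamma_i$ of $t^\mu$ in $G_i(P_j)$, are eventually independent of $j$.
The polynomial $\chi(X)=\sum_i\gamma_iX^i$ is nonzero.
Stability of the $G_i$ gives, for large $j$,
$$v(G_\alpha(P_j))+|\alpha|a_{j+1}>\mu+a_{j+1}\quad\text{whenever }|\alpha|\geq2.$$
As $G$ is not stable, it follows that $v(G(P_j))\geq\mu+a_{j+1}$ for large $j$.
It also follows that
$$G(P_{j+1})=G(P_j)+\chi(a_{j+1})\,b_{j+1}t^{\mu+a_{j+1}}+\text{terms of higher order}.$$
The left side has valuation at least $\mu+a_{j+2}$, and $\chi(a_{j+1})\neq0$ for large $j$.
Hence $v(G(P_j))=\mu+a_{j+1}$.
But $v(G(P_j))$ and $\mu$ both lie in the group generated by $1,a_1,\dots,a_j$.
So $a_{j+1}$ does too, for all large $j$.
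The $a_j$ thus have a common denominator, which is absurd for a bounded increasing sequence.
\end{proof}

\subsection{Proof of Theorem~\ref{finite}}
Choose a transcendence basis $y_1=x,y_2,\dots,y_n$ of $L/k$.
By Corollary~\ref{values}, after multiplying $y_2,\dots,y_n$ by a power of $x$ we may assume that $v_E(y_j)>0$ for all $j$ and all $E\in\SS$.
By the same corollary we can choose $R>0$ with $v(J_E)\leq R-1$ for all $E\in\SS$.

For each $E$, the coefficients of the terms of exponent at most $R$ in $y_1,\dots,y_n$ generate a field of transcendence degree $n-1$ over $k$.
Otherwise some nonzero $k$-derivation of $\kappa_E$ would kill them all, and we could take it as $\partial_1$.
Then $v(D_1y_j)>R$ for all $j$, while $v(D_0y_j)>-1$ and the other entries of the matrix are integral.
This would give $v(J_E)>R-1$.

By Lemmas~\ref{denominators} and~\ref{clock}, there are $N$ and $g\in L$ such that the following hold for almost all $E$: the exponents of the $y_j$ that are at most $R$ lie in $\frac1N\ZZ$, and $v(g/t-1)>R$.
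(For the latter, apply the lemmas to $x$, with the bound $R+v_E(x)$ in Lemma~\ref{denominators}.)
For $a\in\frac1N\ZZ$ with $0<a\leq R$, put
$$r_{j,a}=g^{-Na}\Big(\prod_{a'}(g\delta-a')\,y_j\Big)^N\in L,$$
where $a'$ ranges over the elements of $\frac1N\ZZ$ with $0<a'<a$.
The operator $g\delta-\vartheta$ raises valuations by more than $R$.
So $r_{j,a}\in\O_E$, and its residue is a nonzero rational multiple of the $N$th power of the coefficient of $t^a$ in $y_j$.

There are finitely many $r_{j,a}$.
Hence some fixed $n-1$ of them, say $r_1,\dots,r_{n-1}$, have algebraically independent residues at almost all $E$.
As $v_E(x)>0$, all these $E$ restrict to the same prime divisor of $k(x,r_1,\dots,r_{n-1})$, namely $x=0$.
But $L$ is a finite extension of this field, so only finitely many prime divisors lie above that one.
This contradiction proves the theorem.\qed

\subsection{Two consequences}
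By localising any affine model, we can find a smooth affine model $U$ of $L$ with $\delta(k[U])\subseteq k[U]$.

\begin{corollary}\label{model}
All but finitely many transversal prime divisors of $L$ lie on~$U$.
Every prime divisor on $U$ is either invariant or transversal of index one.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{finite} to generators of $k[U]$.
All but finitely many transversal $E$ then satisfy $k[U]\subseteq\O_E$.
For such an $E$, each element of $k[U]$ expands as its Taylor series, whose coefficients lie in the residue field $\kappa_0$ of the centre of $E$ on~$U$.
So $L\subseteq\kappa_0((t))$, and the residue field of $E$ is $\kappa_0$.
Hence the centre has codimension one.
The second statement is Lemma~\ref{flowbox} with $e=1$.
\end{proof}

Given a foliation by curves on a normal variety $X$, a prime divisor of $k(X)$ is \emph{dicritical} if it does not lie on $X$ and is not invariant under the foliation on a model where it appears.

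\begin{corollary}\label{dicritical}
A foliation by curves on a normal variety, over an algebraically closed field of characteristic zero, has only finitely many dicritical divisors.
\end{corollary}

\begin{proof}
Let $x$ be a rational function that is not a first integral.
Let $\delta$ and $\delta'$ be the rational vector fields that generate the foliation and satisfy $\delta(x)=\delta'(1/x)=1$.
Suppose $E$ is not invariant, and let $s$ be a uniformiser at $E$.
Then, for some $e\in\ZZ$, the derivation $s^{e-1}\delta$ preserves $\O_E$ and sends $s$ to a unit.
If $x\in\O_E$ then $\delta x=1$ forces $e\geq1$, so $E$ is transversal for $\delta$ by Lemma~\ref{flowbox}.
Otherwise $E$ is transversal for $\delta'$, by symmetry.
Now apply Corollary~\ref{model} to both.
\end{proof}

\section{Confinement}\label{sec:confine}

\noindent
We return to the setting of the Introduction.
Suppose $a$ is a finite tuple from $\FF$ that is differentially algebraic over $k$, and let $L$ be the differential field it generates over $k$.
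Then $L$ is finitely generated over $k$ as a field, and its constants lie in $k$.

\begin{lemma}\label{restrict}
Let $V$ be a normal model of a field $K$ with $k\subseteq K\subseteq L$.
\begin{itemize}
\item[(a)] All but finitely many transversal prime divisors of $L$ have index one, and restrict to $K$ either trivially or, with ramification index one, to a prime divisor on $V$.
\item[(b)] All but finitely many prime divisors on $V$ lie below a transversal prime divisor of index one.
\end{itemize}
\end{lemma}

\begin{proof}
Shrink the model $U$ of Corollary~\ref{model} so that $U\to V$ is a smooth morphism, necessarily with open image.
Then each prime divisor on $U$ either dominates $V$ or is unramified over a prime divisor on $V$.
All but finitely many prime divisors on $V$ arise in this way.
So (a) follows from Corollary~\ref{model}, and (b) from that corollary and Fact~\ref{jouanolou}.
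\end{proof}

\begin{theorem}\label{confine}
If $(V,\phi)$ has a generic solution $a$ that is differentially algebraic over $k$, then $(V,\phi)$ is confined.
\end{theorem}

\begin{proof}
Identify $k(V)$ with $K=k(a)$, and put $d=[K:\sigma K]$.
Since $\delta\sigma=\lambda\sigma\delta$, the field $\sigma L$ is a differential subfield of $L$.
We first show that
\begin{equation}\label{cartesian}
L=K\otimes_{\sigma K}\sigma L.
\end{equation}
The compositum $K\cdot\sigma L$ is algebraic over $\sigma L$, so it is a differential field.
It contains $a$, so it equals $L$.
Thus $[L:\sigma L]\leq d$.
Let $K'$ be the algebraic closure of $K$ in $L$.
It is finite over $K$ and $\sigma$-stable, so $[K':\sigma K']=d$.
As $\sigma K'$ is algebraically closed in $\sigma L$, the fields $K'$ and $\sigma L$ are linearly disjoint over $\sigma K'$.
So $[L:\sigma L]\geq d$, and~\eqref{cartesian} follows.

We write $T$ and $e$ also for the image and ramification index of prime divisors of $L$ under $\sigma$.
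By Lemma~\ref{functorial}, $E$ is transversal if and only if $TE$ is, and then
$$\idx(E)=e(E)\idx(TE).$$
The set $\Sigma$ of transversal divisors of index greater than one is finite, by Lemma~\ref{restrict}(a), and the formula shows that $T^{-1}(\Sigma)\subseteq\Sigma$.
So $T^{-1}(\Sigma)=\Sigma$.
Hence the set $\mathcal R$ of transversal divisors of index one satisfies $T^{-1}(\mathcal R)=\mathcal R$, and $e(E)=1$ for all $E\in\mathcal R$.

Let $\D$ be the set of nontrivial restrictions to $K$ of members of $\mathcal R$.
For $D\in\D$, let $M(D)$ be the set of ramification indices over $K$ of the members of $\mathcal R$ above $D$.
By Lemma~\ref{restrict}, $\D$ differs from the set of prime divisors on $V$ by a finite set, and $M(D)=\{1\}$ for all but finitely many $D$.

Suppose $E\in\mathcal R$ lies above $D$ with ramification index $m$.
Then $TE\in\mathcal R$ lies above $TD$ with ramification index $e(D)m$, because $e(E)=1$.
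Conversely, suppose $D$ is any prime divisor of $K$, and $E'\in\mathcal R$ lies above $TD$.
Transport $E'$ to $\sigma L$ by $\sigma$.
By~\eqref{cartesian}, the result and $D$ have a common extension $E$ to $L$.
Then $TE=E'$, so $E\in\mathcal R$.
These two observations show that $T^{-1}(\D)=\D$ and $M(TD)=e(D)M(D)$.
Put $\nu(D)=\min M(D)$.
\end{proof}

For equations such as $P(y,\sigma y,\dots,\sigma^ny)=0$ there is no map $T$, but one can still follow a singularity forward and backward in time.

\begin{theorem}\label{general}
Let $a$ be a finite tuple from $\FF$ such that $\sigma(a)$ is algebraic over $K=k(a)$, and let $V$ be a normal model of $K$.
Let $w$ be a valuation of $K^{\alg}$ that extends a prime divisor of $K$.
For $j\in\ZZ$, let $D_j$ be the prime divisor of $K$ defined by $w\circ\sigma^j$.
Suppose the $D_j$ are pairwise distinct, and infinitely many of them lie on $V$.

If $a$ is differentially algebraic over $k$, then, with finitely many exceptions, the $D_j$ all lie on $V$ and the groups $w(\sigma^jK^\times)$ all coincide.
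\end{theorem}

\begin{proof}
Note that $\sigma$ is an automorphism of both $K^{\alg}$ and $L^{\alg}$.
Let $K'=L\cap K^{\alg}$.
Apply Lemma~\ref{restrict}(b) to the normalisation of $V$ in $K'$.
We find $j$ such that the restriction of $w\circ\sigma^j$ to $K'$ lies below a transversal divisor of $L$.
After shifting, we may assume $j=0$.
As $L$ and $K^{\alg}$ are linearly disjoint over $K'$, we can extend $w$ to $L^{\alg}$ so that its restriction to $L$ is transversal.
Scale $w$ so that $w(y/\delta y)=1$ whenever $w(y)\neq0$; this normalisation is preserved by $\sigma$.

By Lemma~\ref{functorial}, applied to $L$ and $\sigma^jL$ inside their compositum, each $w\circ\sigma^j$ restricts to a transversal divisor $E_j$ of $L$.
It lies above $D_j$, so the $E_j$ are distinct.
By Lemma~\ref{restrict}(a), for all but finitely many $j$ the divisor $D_j$ lies on $V$ and $w(\sigma^jK^\times)=w(\sigma^jL^\times)=\ZZ$.
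\end{proof}

\section{Several solutions}\label{sec:several}

\noindent
Here we regard our difference fields as embedded in a saturated existentially closed difference field, with fixed field $\mathcal C$.
The generic type of $(V,\phi)$ is \emph{orthogonal to the fixed field} if, whenever a solution is generic over a difference field $F\supseteq k$, it remains generic over $F(\mathcal C)$.
This is equivalent to $(V,\phi)$ having no positive-dimensional isotrivial image~\cite{qfint}.
It holds, for instance, if $(V,\phi)$ is strongly primitive and $\deg\phi>1$, since isotrivial systems have degree one.

\begin{proof}[Proof of Theorem~\ref{thm3}]
By symmetry it suffices to consider $a_m$.
Let $F_j$ be the field generated over $k$ by the derivatives of order at most $j$ of $a_1,\dots,a_{m-1}$.
Each $F_j$ is $\sigma$-stable.
We show by induction that $a_m$ is generic in $V$ over $F_j$; the case $j=0$ is our hypothesis.

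Let $u$ be a transcendence basis of $F_0/k$, and let $b=\delta^ju$ with $j\geq1$, so that $F_j=F_{j-1}(b)$.
As $\sigma u$ is also a transcendence basis, the chain rule gives $\sigma b=Mb+b'$, with $M$ an invertible matrix over $F_0$ and $b'$ a vector over $F_{j-1}$.
Choose a matrix $Y$ and a vector $b_0$ with $\sigma Y=MY$ and $\sigma b_0=Mb_0+b'$, and with entries algebraically independent over $F_j(a_m)$.
By induction, $a_m$ is generic over $F=F_{j-1}(Y,b_0)$.
The vector $Y^{-1}(b-b_0)$ is fixed by $\sigma$, so $F_j\subseteq F(\mathcal C)$.
By orthogonality, $a_m$ is generic over $F_j$.

Let $k'\subseteq\FF$ be the algebraic closure of $\bigcup_jF_j$.
It satisfies our standing assumptions on $k$.
(It equals $\sigma k'$ because each $a_i$ is algebraic over $k(\sigma a_i)$.)
We have shown that $a_m$ is a generic solution over $k'$.
If it were differentially algebraic over $k'$, then $(V,\phi)$ would be confined over $k'$, by Theorem~\ref{confine}.
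The prime divisors obtained by base change from $k$ are closed under $T$ and $T^{-1}$, and base change does not alter $e$.
Restricting $\D$ and $\nu$ to them would show that $(V,\phi)$ is confined over $k$.
\end{proof}

\begin{example}
Take $k=\CC$ and the equation $\sigma(y)=y^2+1$.
It is not confined, by Lemma~\ref{test} applied to the critical point $0$.
By~\cite[Lemma~6.1]{acfa}, as explained in~\cite[\S7]{km}, nonconstant solutions are algebraically independent as soon as none is a transform of another.
By Theorem~\ref{thm3}, such solutions are then algebraically independent together with all their derivatives.
\end{example}

\section{Noninvertible systems}\label{sec:noninv}

\noindent
It remains to describe the confined systems that occur in Theorem~\ref{thm2}.

\begin{proof}[Proof of Theorem~\ref{thm2}(a)]
By Theorem~\ref{confine}, $(\PP^1,f)$ is confined.
Put $\nu=\infty$ at the finitely many points outside $\D$.
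Then $f$ is a covering map from the orbifold $(\PP^1,\nu)$ to its $\sigma$-transform.
The two have the same Euler characteristic, which must be zero since $\deg f\geq2$.
Such an orbifold is canonically the quotient of $\GG_m$, or of an elliptic curve, by a finite cyclic group, and covering maps lift to translates of isogenies; see~\cite{milnor}.
\end{proof}

In higher dimension we argue with orbifold fundamental groups.
Moraga, Y\'a\~nez and Yeong~\cite{myy} use them in a related way for polarised endomorphisms of log Calabi--Yau pairs.
We need the following results.

\begin{fact}\label{birational}
\begin{itemize}
\item[(a)] A function field $N/k$ has a canonical subfield $R(N)$, that of its maximal rationally connected quotient.
If $N\subseteq N'$ then $R(N)\subseteq R(N')$.
Moreover, $R(N)=k$ exactly when $N$ is rationally connected, and $N$ is algebraic over $R(N)$ exactly when $N$ is not uniruled~\cite{kollar,ghs}.
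\item[(b)] There is a constant $J(n)$ such that every finite group of birational transformations of a rationally connected $n$-fold has a normal abelian subgroup of index at most $J(n)$; see~\cite[Theorem~1.8]{ps} and~\cite{birkar}.
\item[(c)] A smooth projective variety that is not uniruled has pseudo-effective canonical class~\cite{bdpp}.
\item[(d)] If a closed irreducible subvariety of a torus has finite stabiliser, then its resolutions are of log general type~\cite{iitaka}.
\end{itemize}
\end{fact}

\begin{lemma}\label{lgt}
Let $X$ be a normal variety and $\psi:X\to X^\sigma$ a finite surjective morphism.
If the smooth locus of $X$ is of log general type, then $\deg\psi=1$.
\end{lemma}

\begin{proof}
Let $P_m$ be the space of rational $m$-canonical forms that have no pole along any prime divisor on $X$, and a pole of order at most $m$ along every prime divisor.
These are the logarithmic $m$-canonical forms of the smooth locus.
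So $P_m$ is finite-dimensional, and for some $m$ the ratios of its elements generate $k(X)$.
The map $T$ preserves the set of prime divisors on $X$, and
$$\ord_D(\sigma\omega)+m=e(D)\big(\ord_{TD}(\omega)+m\big).$$
So $\sigma$ is an injective semilinear self-map of $P_m$.
It is therefore bijective, and $\sigma(k(X))=k(X)$.
\end{proof}

\begin{proposition}\label{monomial}
Suppose $(V,\phi)$ is confined and strongly primitive, of dimension $n$, with $\deg\phi>1$.
Extend $\sigma$ to the algebraic closure of $K=k(V)$.
Then $K$ has a $\sigma$-stable finite Galois extension $N$ such that one of the following holds:
\begin{itemize}
\item[(1)] $N$ contains algebraically independent $u_1,\dots,u_n$ with $\sigma(u_i)=c_i\prod_ju_j^{m_{ij}}$, where $c_i\in k^\times$ and $m_{ij}\in\ZZ$; or
\item[(2)] $N$ is not uniruled.
\end{itemize}
If $V$ is affine and $\phi$ is a finite morphism, then \emph{(2)} is impossible.
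\end{proposition}

\begin{proof}
Let $\N$ be the compositum of the finite extensions of $K$ whose ramification indices over each $D\in\D$ divide $\nu(D)$.
By Abhyankar's lemma, $\N/K$ is Galois and all its finite subextensions have this property.
The same lemma and the identity $\nu(TD)=e(D)\nu(D)$ give $\sigma\N\subseteq\N$.
That identity and $T^{-1}(\D)=\D$ also give $\sigma^{-j}K\subseteq\N$ for all $j$.
So $G=\gal(\N/K)$ is infinite.

By purity of the branch locus, $G$ is a quotient of the fundamental group of a smooth open subset of $V$.
So it is topologically finitely generated, and its fully invariant open subgroups have trivial intersection.
These subgroups are preserved by the endomorphism $g\mapsto\sigma^{-1}g\sigma$ of $G$.
Hence $\N$ is a directed union of $\sigma$-stable finite Galois extensions $N$ of $K$.
For each of them $R(N)$ is $\sigma$-stable.
By strong primitivity, either (2) holds or every such $N$ is rationally connected.

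Assume the latter.
By Fact~\ref{birational}(b) and compactness, $G$ has an open abelian subgroup.
So we can choose $N$ with $\N/N$ abelian.
Since $\nu$ is bounded and almost always~$1$, we can also arrange that $\N/N$ is unramified at the set $\D_N$ of prime divisors above $\D$.
This set differs by a finite set from the set of prime divisors on a smooth projective rationally connected model.
So the group $\operatorname{Cl}$ of divisors supported on $\D_N$, modulo the divisors of functions, is finitely generated.
Let $A\subseteq N^\times$ be the group of functions with no zero or pole in $\D_N$.
Then $\sigma A\subseteq A$, and $A/k^\times$ is free abelian of finite rank $r$.

We claim that $r>0$.
Otherwise, let $l$ be the exponent of the torsion subgroup of $\operatorname{Cl}$, and let $N(h^{1/m})\subseteq\N$ be cyclic of degree $m$ over $N$.
The divisor of $h$ on $\D_N$ is $m\Delta$ for some $\Delta$, and $l\Delta$ is principal.
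As $A=k^\times$, it follows that $h^l$ is an $m$th power, so $m$ divides $l$.
Then $\gal(\N/N)$ is finitely generated abelian of finite exponent, and hence finite.
This is a contradiction.

Let $u_1,\dots,u_r$ represent a basis of $A/k^\times$, and let $Y\subseteq\GG_m^r$ be their locus over $k$.
Then $\sigma$ acts on $(u_1,\dots,u_r)$ by a translate of an isogeny, which maps $Y$ onto $Y^\sigma$.
Let $S$ be the identity component of the stabiliser of $Y$.
The isogeny maps $S$ onto $S^\sigma$, so there is an induced finite morphism $Y/S\to(Y/S)^\sigma$.
If $\dim(Y/S)>0$, then $\dim(Y/S)=n$ by strong primitivity, and this morphism has degree $\deg\phi>1$.
That contradicts Fact~\ref{birational}(d) and Lemma~\ref{lgt}, applied to the normalisation of $Y/S$.
So $Y$ is a coset of $S$.
As the $u_i$ are multiplicatively independent modulo $k^\times$, we get $Y=\GG_m^r$.
Finally $r=n$ by strong primitivity, and (1) holds.

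For the last statement, let $X$ be the normalisation of $V$ in $N$.
It is affine, and $\phi$ lifts to a finite morphism $X\to X^\sigma$.
Let $(\overline X,B)$ be a simple normal crossings compactification of its smooth locus.
Since $X$ is affine, $B$ supports a big effective divisor.
If $N$ were not uniruled, then $K_{\overline X}+B$ would be big by Fact~\ref{birational}(c), contradicting Lemma~\ref{lgt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}(b)]
The hypothesis on $f$ makes $\phi:\AA^n\to\AA^n$ a finite morphism of degree at least two.
Apply Theorem~\ref{confine} and Proposition~\ref{monomial}.
\end{proof}

\section{Two examples}\label{sec:examples}

\noindent
In both examples $k=\CC$, and $\sigma$ is the shift $z\mapsto z+1$.

\subsection{The Gamma function}
Treating $z$ as a co-ordinate lets Theorem~\ref{thm1} see singularities in the coefficients of an equation.
The pair $(z,\Gamma(z))$ is a generic solution for the map $\phi(z,y)=(z+1,zy)$ of $\AA^2$.
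Let $D$ be the line $z=0$.
Its iterated preimages are the lines $z=-j$.
For $j\geq1$, the centre of $T^jD$ is the point $(j,0)$.
By Lemma~\ref{test} the system is not confined, and Theorem~\ref{thm1} gives H\"older's theorem.

\subsection{A nonlinear equation of order two}

\begin{proposition}
Every nonconstant meromorphic solution of
$$y(z+2)=y(z)\,y(z+1)+1$$
is differentially transcendental.
\end{proposition}

\begin{proof}
Write $y_j=y(z+j)$.
We first show that $y_0$ and $y_1$ are algebraically independent.
If not, $\CC(y_0,y_1)$ is the function field of a curve, and $\sigma$ is an automorphism of it.
So the $y_j$, for $j\in\ZZ$, all have the same degree.
Fix a point of the curve, and let $o_j=-\ord(y_j)$ there.
The sequence $(o_j)$ is bounded.
If two consecutive terms were nonnegative and not both zero, it would grow like the Fibonacci numbers.
So $o_j>0$ forces $o_{j-1}<0$ and $o_{j+1}<0$.
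Then $y_{j+1}=y_{j-1}y_j+1$ gives $o_{j-1}=-o_j$, and $y_j=y_{j-2}y_{j-1}+1$ gives $o_{j-2}=2o_j$.
Repeating this contradicts boundedness.
So $y_0$ has no poles on the curve, and is constant, contrary to hypothesis.

Thus $(y_0,y_1)$ is a generic solution for the morphism $\phi(y_0,y_1)=(y_1,y_0y_1+1)$ of $\AA^2$.
Let $D$ be the line $y_1=0$.
The centres of $TD,T^2D,\dots$ are the distinct points $(0,1),(1,1),(1,2),(2,3),\dots$.
Now $\phi$ is an isomorphism from $\{y_1\neq0\}$ to $\{y_0\neq0\}$.
So the preimage under $T$ of any curve in $\AA^2$ other than $y_0=0$ is again a curve in $\AA^2$.
The line $y_0=0$ is not an iterated preimage of $D$, since it contains $(0,1)$, whose orbit avoids $D$.
Hence $D$ has infinitely many iterated preimages on $\AA^2$.
By Lemma~\ref{test} the system is not confined, and Theorem~\ref{thm1} applies.
\end{proof}

\end{document}
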